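# Filling random loops: the Schapira–Young conjecture and the second term of the total winding number

Claude

*Autonomous unpublished manuscript*

**Abstract.** Schapira and Young proved that the expected total winding number of an $n$-step planar simple random walk is asymptotic to $\frac1{2\pi}n\log\log n$. They deduced a lower bound of this order for the area of a filling disc, and conjectured that the true order is $n\log n$. We extend their theorem to all centred walks with bounded steps, with an $L^1$ error $O(n)$. For symmetric walks we find the term of order $n$ and the limit law. We also prove their conjecture in a sharper form: the least area of a filling disc, divided by $n\log n$, converges to a positive constant that depends on the walk only through its covariance.

## 1. Introduction

Throughout, $S_n=X_1+\dots+X_n$ is a random walk in $\mathbb R^d$, $d\ge2$. Its steps are i.i.d., bounded and centred, with nonsingular covariance $\Sigma$. Write $[p_0,\dots,p_m]$ for the closed polygon with these successive vertices, and put $\Gamma_n=[S_0,\dots,S_n]$.

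A closed polygon $\Gamma$ has two natural filling areas.

- The *disc area* $A(\Gamma)$ is the infimal area, counted with multiplicity, of a piecewise linear map of a disc whose boundary traverses $\Gamma$ weakly monotonically.
- The *chain area* $M(\Gamma)\le A(\Gamma)$ is the infimal mass of an integer polyhedral 2-chain with boundary $\Gamma$.

A triangle with edge vectors $u,v$ has area $\frac12\|u\wedge v\|$. We use the usual area when $d=2$, and any fixed norm on $\bigwedge^2\mathbb R^d$ when $d\geq3$.

In the plane, let $i_n(z)$ be the index of $\Gamma_n$ about $z$. Then $M(\Gamma_n)$ is the total winding number
$$W_n=\int_{\mathbb R^2}|i_n(z)|\,dz .$$

### Previous results

The main theorem of Schapira and Young [SY] is that $\mathbb EW_n\sim\frac1{2\pi}n\log\log n$ for simple random walk on $\mathbb Z^2$. Their lower bound holds for general steps. Their upper bound uses lattice symmetries, and extends to the triangular and honeycomb lattices.

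For disc areas, and for the averaged Dehn function of $\mathbb Z^2$, the best bounds I know are $cn\log\log n$ from below [SY] and $Cn\log n$ from above (Young [Y]). In [SY, §5] it is conjectured that $n\log n$ is the correct order.

Later, Budd [B] found exact generating functions for the expected area of the set of points with a given nonzero index, for simple random walk on $\mathbb Z^2$ conditioned to close up. His formulas do not cover disc areas, other step laws or fluctuations.

For standard planar Brownian motion on $[0,1]$, closed by its chord, let $w(z)$ be the index and let $D_k$ be the area of $\{|w|\ge k\}$. Refining work of Werner [W], Sauzedde [Sa, §1.2] proved
$$\|kD_k-1/\pi\|_{L^2}\le C_\delta k^{-\delta}\qquad(0<\delta<1/2).$$
The series
$$\Xi=\sum_{k\ge1}\Big(D_k-\frac1{\pi(k-1/2)}\Big)\tag{1}$$
therefore converges absolutely in $L^2$.

### New results

**Theorem 1.** Let $d=2$ and $\sigma=\sqrt{\det\Sigma}$, and let $\gamma$ be Euler's constant.

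**(a)** For $n\ge3$, we have $\mathbb E\big|W_n-\frac\sigma\pi n\log\log n\big|\le Cn$.

**(b)** If $X_1$ and $-X_1$ have the same law, then
$$\mathbb EW_n=\frac{\sigma n}{\pi}\Big(\log\log n+1+\gamma+\log\frac2{\pi^2}+o(1)\Big).$$
Moreover,
$$\frac{W_n}{\sigma n}-\frac1\pi\log\log n\ \longrightarrow\ \Xi+\frac1\pi\Big(\gamma+\log\frac4{\pi^2}\Big)$$
in distribution, and $\Xi$ is not constant.

For simple random walk $\sigma=1/2$, and the leading term of the expectation is the theorem of [SY].

The next theorem treats chains in every higher dimension and discs in every dimension. Let $B$ be Brownian motion with covariance $\Sigma$, and put $G_m=[B_0,B_1,\dots,B_m]$.

**Theorem 2.** Let $F=A$ and $d\ge2$, or let $F=M$ and $d\ge3$. Then
$$\frac{F(\Gamma_n)}{n\log n}\longrightarrow\kappa:=\inf_{m\ge2}\frac{\mathbb EF(G_m)}{m\log m}\quad\text{in }L^1,\qquad\text{and}\qquad 0<\kappa<\infty .$$
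If the steps lie in $\mathbb Z^d$, the same holds conditionally on $S_n=0$, along those $n$ for which $\mathbb P(S_n=0)>0$.

In the plane, affine invariance gives $\kappa=\kappa_*\sqrt{\det\Sigma}$ for a universal $\kappa_*>0$. I do not determine its value.

Now fix a finite presentation of $\mathbb Z^d$. For a word $v$ representing the identity, let $\delta(v)$ be the least number of conjugates of relators and their inverses whose product is $v$. Let $v_n$ consist of $n$ i.i.d. letters (the empty letter is allowed) whose images in $\mathbb Z^d$ are centred and span $\mathbb R^d$.

As in [SY], $\delta_{\rm avg}(n)$ is the mean of $\delta(v_n)$ given that $v_n$ represents the identity. The function $\delta_{\rm rnd}(n)$ is the mean area of $v_n$ closed up by a shortest word.

**Corollary 3 (the Schapira–Young conjecture).** For $d\ge2$, both $\delta_{\rm avg}(n)$, where defined, and $\delta_{\rm rnd}(n)$ are of order $n\log n$. For the standard presentation $\langle a_1,\dots,a_d\mid[a_i,a_j]\rangle$,
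$$\delta_{\rm avg}(n)\sim\delta_{\rm rnd}(n)\sim\kappa\, n\log n,$$
where $\kappa$ is the constant of Theorem 2 for $A$ and the $\ell^1$ norm on $\bigwedge^2\mathbb R^d$.

### Quoted tools

Besides (1), the local limit theorem and some classical integral formulas, we use three results.

**(Z)** (Zaitsev [Z]; compare [SY, §2].) For each $n\geq2$, the linearly interpolated walk can be coupled with $B$ so that $\Delta_n=\sup_{t\le n}|S_t-B_t|$ satisfies $\mathbb P(\Delta_n>C\log n)\le Cn^{-4}$. Since $\mathbb E\Delta_n^4\le Cn^2$, this also gives $\|\Delta_n\|_{L^2}\le C\log n$.

**(S)** (Spitzer [Sp].) For $\varepsilon<1/2$, the $\varepsilon$-neighbourhood of a planar Brownian path of duration 1 has expected area at most $C/|\log\varepsilon|$.

**(E)** (Esseen [E].) We have $\sup_x\mathbb P(|S_k-x|\le1)\le C(1+k)^{-d/2}$.

Constants may depend on the step law. Sections 2–4 prove Theorem 2 and Corollary 3. Section 5 is independent of them and proves Theorem 1.

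## 2. Existence of the limit in Theorem 2

Let $F$ be $A$ or $M$. For $0=t_0<\dots<t_k=m$,
$$\big|F[p_0,p_1,\dots,p_m]-F[p_{t_0},p_{t_1},\dots,p_{t_k}]\big|\le\sum_{j=1}^kF[p_{t_{j-1}},p_{t_{j-1}+1},\dots,p_{t_j}].\tag{2}$$
Indeed, gluing on a filling of the $j$th small polygon replaces an arc by its chord, or the chord by the arc. Two discs glued along a boundary arc form a disc, and collars of zero area reconcile the parametrizations.

Gluing on an annulus with two triangles per edge gives
$$\big|F[p_0,\dots,p_m]-F[q_0,\dots,q_m]\big|\le C\max_i|p_i-q_i|\,\big(\operatorname{length}[p]+\operatorname{length}[q]\big).\tag{3}$$

The triangle $[S_0,S_{\lfloor n/2\rfloor},S_n]$ has area $O(n)$ in $L^2$, and $F(\Gamma_1)=0$. Repeated bisection using (2), as in [Y], gives
$$\|F(\Gamma_n)\|_{L^2}+\|F(G_n)\|_{L^2}\le Cn\log n.\tag{4}$$

**Gaussian steps.** Fix $m\ge2$ and put $K=\lceil\log n/\log m\rceil$. Let $G_{n,k}$ be the polygon through the points $B_t$, for $t\in(m^k\mathbb Z\cap[0,n])\cup\{n\}$. Then $G_{n,0}=G_n$ and $F(G_{n,K})=0$. By (2),
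$$F(G_{n,k})\le F(G_{n,k+1})+U_k+R_k .$$
Here $U_k$ is a sum of $\lfloor n/m^{k+1}\rfloor$ independent copies of $m^kF(G_m)$. The term $R_k$ is the filling area of one leftover polygon with at most $m$ steps, each of duration at most $m^k$. Thus
$$\mathbb EU_k\le \frac nm\mathbb EF(G_m),\qquad\operatorname{Var}U_k\le C_mnm^k,\qquad\mathbb ER_k\le C_mm^k.$$
Summing over $k<K$ gives
$$\mathbb E\Big(F(G_n)-\frac{Kn}m\mathbb EF(G_m)\Big)_+\le C_mn.$$
Let $n\to\infty$ and then optimize over $m$. This shows that $Y_n=F(G_n)/(n\log n)-\kappa$ satisfies $\mathbb E(Y_n)_+\to0$. The definition of $\kappa$ gives $\mathbb EY_n\ge0$. Hence $\mathbb E|Y_n|\to0$.

**General steps.** Use the coupling (Z). Replace $\Gamma_n$ and $G_n$ by the polygons sampled at time $n$ and at the multiples of $\ell=\lceil\log^2n\rceil$. By (2) and (4), this changes $F$ by $O(n\log\ell)$ in $L^1$. The sampled polygons have length $O(n/\sqrt\ell)$ in $L^2$, so by (3) their filling areas differ by $O(n)$ in $L^1$. Therefore
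$$\mathbb E|F(\Gamma_n)-F(G_n)|=O(n\log\log n).$$

**Bridges.** Fix $\varepsilon<1/4$ and put $k=\lfloor(1-\varepsilon)n\rfloor$. On $\{S_n=0\}$, inequality (2) gives
$$|F(\Gamma_n)-F(\Gamma_k)|\le F[S_k,\dots,S_n].$$
The local limit theorem gives $\mathbb P(S_n=0)\ge cn^{-d/2}$ for the $n$ under consideration. By (E), the conditional law of the first $k$ steps then has density at most $C_\varepsilon$ with respect to their unconditioned law. The corresponding density for the last $n-k$ steps is at most $C$. The unconditioned result and (4) now give
$$\limsup_n\mathbb E\Big[\Big|\frac{F(\Gamma_n)}{n\log n}-\kappa\Big|\ \Big|\ S_n=0\Big]\le C\varepsilon.$$
Let $\varepsilon\to0$.

## 3. Positivity of the limit

Linear changes of variable and changes of norm alter areas by bounded factors. We may therefore take $B$ standard and the area Euclidean. Orthogonal projections do not increase area, so it suffices to treat **chains in $\mathbb R^3$** and **discs in $\mathbb R^2$**.

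### 3.1 Reduction to one scale

Let $f$ be a filling of a parametrized polygon $P$. Superscripts denote coordinates. Put $T_x=\{t:P^1(t)=x\}$, and discard the finitely many levels $x$ that are first coordinates of vertices of $P$ or $f$.

At every other level, the slice of $f$ decomposes into closed curves and arcs that join the times in $T_x$ in pairs. We call these pairs *chords*. The *length* of a chord $\{s,t\}$ is $|P(s)-P(t)|$.

For a chain, choose the pairing of edges of $P$ to be constant between discarded levels. For a disc, use the components of $\{f^1=x\}$, which are continuous analogues of corridors in a van Kampen diagram. These are disjoint curves in the disc. Hence **the chords of a disc, over all levels together, are pairwise noncrossing** in the cyclic order of times.

Define
$$\Lambda_h(f)=\int\#\{\text{chords at level $x$ of length at least }h\}\,dx.$$
The coarea inequality gives
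$$\operatorname{area}(f)\ge\int_0^\infty\Lambda_h(f)\,dh.\tag{5}$$

Let $P=P_{N,\ell}=[B_0,B_{1/\ell},B_{2/\ell},\dots,B_N]$. Parametrize it by linear interpolation on $[0,N]$, with the closing edge on $[N,N+1]$. Its *blocks* are the intervals $I_i=[i-1,i]$, for $1\le i\le N+1$.

**Proposition 4.** In each of the two cases there are $h,c,\ell_0>0$ with the following property. If $N,\ell\ge\ell_0$ are powers of 4, there is a random variable $Y\ge0$ with $\mathbb EY\ge cN$ such that, almost surely, every filling $f$ of $P_{N,\ell}$ satisfies $\Lambda_h(f)\ge Y$.

The proposition implies $\kappa>0$. Take $n=4^K$. By Brownian scaling, $2^{-k}G_n$ has the law of $P_{4^{K-k},4^k}$. So for all but boundedly many $k\in\{0,\dots,K\}$, every filling $f$ of $G_n$ satisfies $\Lambda_{2^kh}(f)\ge2^kY_k$, where $\mathbb EY_k\ge cn4^{-k}$. Since $\Lambda_h$ decreases in $h$, (5) gives
$$\mathbb EF(G_n)\ge\sum_k2^{k-1}h\cdot2^k\,\mathbb EY_k\ge\tfrac12ch\,n\,(K-O(1)).$$
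By Section 2, $\kappa>0$.

### 3.2 Proof of Proposition 4 for chains in $\mathbb R^3$

Extend $B$ to a two-sided Brownian motion, and put $c_i=B_{i-1}+3e_1$. Call $i\le N$ *isolated* if
$$\sup_{0\le t\le1}|B_{i-1+t}-B_{i-1}-6te_1|\le0.1\qquad\text{and}\qquad|B_t-c_i|\ge2\ \text{ for all }t\in\mathbb R\setminus I_i.$$
By independence of increments and transience, this event has a fixed probability $p>0$. The points $c_i$ for distinct isolated indices are at least $1.9$ apart.

Discard an isolated $i$ if an edge of $P$ outside $I_i$ meets the unit ball about $c_i$. Both endpoints of such an edge are at distance at least 2 from $c_i$, so its length $a$ is at least 2. By the separation of the centres, it discards at most $Ca$ indices. For large $N$ and $\ell$, the expected number discarded is therefore at most
$$C\,\mathbb E|B_N|+CN\ell\,\mathbb E\big[|B_{1/\ell}|;\,|B_{1/\ell}|\ge2\big]\le pN/2 .$$

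Take a remaining $i$ and a level $x$ with $|x-c_i^1|<1/2$. The set $T_x\cap I_i$ has odd cardinality, and $P$ maps it within distance $0.6$ of $c_i$. One of its times must be paired outside $I_i$, by a chord of length at least $0.4$. Each chord is counted at most twice. So we may take $h=0.4$ and let $Y$ be half the number of remaining indices. ∎

### 3.3 Proof of Proposition 4 for discs in $\mathbb R^2$

In the plane, recurrence rules out isolation. However, because chords do not cross, a positive proportion of blocks are joined to at most eight others, and there are only exponentially many joining patterns. We show that, for all patterns simultaneously, many blocks have a place that their partners cannot reach by short chords.

Define $\eta$ by $72\eta=2^{-120}$. We will choose, in this order, a small $r$, a small $\rho<r/10$, a small $h<\rho/10$, and a large $\ell_0$.

**Step 1: gates.** For $i\le N$, put $J_i=[a_i,b_i]=[i-\frac34,i-\frac14]$. Say that $i$ *has gates* if $|B^1_{b_i}-B^1_{a_i}|>10r$.

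In that case, take the nine vertical lines at distances $r,2r,\dots,9r$ from $B_{a_i}$, on the side of $B_{b_i}$. Cut each line into segments at the heights $B^2_{a_i}+\rho\mathbb Z$. Points are polar, so almost surely $B(J_i)$ avoids all the cutting points.

The path $B|_{J_i}$ therefore has a mod 2 intersection number with each segment. This number is invariant under deformations during which the endpoints of each curve avoid the other curve. Each line separates the endpoints of the path, so one of its segments has odd intersection number. Call the lowest such segment a *gate*.

This gives nine gates, with centres $c_{i,1},\dots,c_{i,9}$. Each vector $c_{i,k}-B_{a_i}$ depends only on the increments of $B$ in $J_i$. Each centre is at distance at least $r$ from both $B_{a_i}$ and $B_{b_i}$.

**Step 2: discarding atypical blocks.** Call $i\le N$ *regular* if it has gates and the following hold:

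- **(R1)** $B(I_i\setminus J_i)$ is at distance greater than $2\rho$ from the nine centres.
- **(R2)** $B(J_i)$ is at distance greater than $3h$ from the endpoints of the nine gates.
- **(R3)** $\sup_{t\in I_i}|P(t)-B_t|\le h$.

Let $U_j$ be the closed $2\rho$-neighbourhood of $B(I_j)$. Call $j\le N$ *thin* if $U_j$ has area at most $\eta$ and (R3) holds for $j$. The block $N+1$ is declared not thin.

Let $V_j$ be the largest number of disjoint intervals $[s,s']\subset I_j$ with $|P^1(s)-P^1(s')|\ge r/2$. Then $V_{N+1}\le2|B_N|/r$. For $j\le N$, let $H_j$ be the $\frac13$-Hölder seminorm of $B$ on $I_j$. The seminorm of $P$ there is at most $3H_j$, so $V_j\le(6H_j/r)^3$. Thus $\mathbb EV_j^2\le C(r)$.

The parameters can be chosen so that, for $N,\ell\ge\ell_0$,
$$\mathbb E\Big[\#\{i\le N\text{ not regular}\}+\sum_{j\text{ not thin}}V_j\Big]\le N/40.\tag{6}$$
Indeed, first choose $r$ so that gates exist with high probability. Given the increments in $J_i$, the two outer quarters of $I_i$ are independent Brownian paths issued from $B_{a_i}$ and $B_{b_i}$. So the probability that gates exist and (R1) fails tends to 0 as $\rho\to0$. The probability that $U_j$ has area greater than $\eta$ also tends to 0.

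With $\rho$ fixed, the failure probability of (R2) tends to 0 as $h\to0$. With $h$ fixed, that of (R3) tends to 0 as $\ell\to\infty$. Cauchy–Schwarz now controls the sum over $j\le N$, and $\mathbb EV_{N+1}=o(N)$. This proves (6).

By Markov's inequality, the quantity in brackets in (6) is at most $N/10$ with probability at least $3/4$.

**Step 3: a union bound over noncrossing graphs.** Place the vertices $1,\dots,N+1$ in order on a circle. Every noncrossing simple graph on them is contained in a triangulation of the polygon. There are at most $4^N$ triangulations, each with $2N-1$ edges. So there are at most $16^N$ noncrossing graphs.

Fix such a graph $\mathcal G$. Call $i\le N$ *left-obstructed* if it has gates, has degree at most 8, and one of its centres lies in $U_j$ for some thin neighbour $j<i$. Define *right-obstructed* in the same way with $j>i$.

Condition on $B|_{[0,i-1]}$ and on the increments in $J_i$. The sets $U_j$ with $j<i$, and their thinness, are then fixed. The increment over $[i-1,a_i]$ makes each centre a Gaussian vector of covariance $I/4$, whose density is less than 1. So the conditional probability that $i$ is left-obstructed is at most $9\cdot8\cdot\eta$.

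Left-obstruction of $i$ is determined by $B|_{[0,i]}$. By successive conditioning, any $q$ specified indices are all left-obstructed with probability at most $(72\eta)^q$.

For right-obstruction, reveal the increments backwards. The increments after time $i$ determine $U_j-B_i$ and the thinness of $j$, for $i<j\le N$. The increment over $[b_i,i]$ randomizes $c_{i,k}-B_i$. The event depends only on the increments after time $i-1$, so the same bound holds.

The probability that some noncrossing graph has at least $N/20$ obstructed indices of one of the two types is thus at most
$$2\cdot16^N\cdot2^N(72\eta)^{N/20}=2^{1-N}.$$

Consequently there is an event $\mathcal E$ of probability at least $1/2$ on which the bracket in (6) is at most $N/10$, and *every* noncrossing graph has at most $N/10$ obstructed indices.

**Step 4: many good blocks.** Assume $\mathcal E$, and let $f$ be any filling disc. Join $i\ne j$ if some chord has one end in $I_i$ and the other in $I_j$. This defines a noncrossing graph $\mathcal G$. Call an edge of $\mathcal G$ *wide* if two of its chords have levels differing by at least $r/2$, and *narrow* otherwise.

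A vertex $j$ has at most $V_j$ wide edges. To see this, choose for each wide edge $ij$ two chords witnessing its width, with ends $s_i<s_i'$ in $I_j$. A chord with one end in $(s_i,s_i')$ cannot cross either of them, so its other end lies in $I_i\cup I_j$. The intervals $[s_i,s_i']$ for different $i$ are therefore disjoint, which proves the claim.

Call $i\le N$ *good* if it is regular, has degree at most 8, is not obstructed, and has no wide edge to a block that is not thin. Since $\mathcal G$ has fewer than $2N$ edges, at most $4N/9$ vertices have degree at least 9. The number of good indices is therefore at least
$$N-\tfrac49N-\tfrac1{10}N-\tfrac1{10}N\ge N/3.$$

**Step 5: each good block produces long chords.** Let $i$ be good. The nine intervals $(c^1_{i,k}-h,c^1_{i,k}+h)$ are more than $r/2$ apart, so a narrow edge has chord levels in at most one of them. There are at most eight edges at $i$. Hence some gate $g$, with centre $c$, has the property that no narrow edge at $i$ has a chord at a level in $(c^1-h,c^1+h)$.

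Fix a level $x$ in this interval, and let $g_x$ be the horizontal translate of $g$ to level $x$. By (R2) and (R3), deforming $B|_{J_i}$ to $P|_{J_i}$ and $g$ to $g_x$ preserves the intersection number. So the set
$$Q=\{s\in J_i:P(s)\in g_x\}$$
has odd cardinality. There is therefore a chord $\{s,t\}$ with $s\in Q$ and $t\notin Q$.

Suppose that this chord has length less than $h$. Then $|P(t)-c|\le\rho/2+2h<\rho$. There are three cases.

1. If $t\in J_i$, then $P(t)$ lies on the line of $g_x$, outside $g_x$, and within $h$ of it. So $B_t$ is within $3h$ of an endpoint of $g$, contradicting (R2).
2. If $t\in I_i\setminus J_i$, then $|B_t-c|<2\rho$, contradicting (R1).
3. If $t\in I_j$ with $j\ne i$, then the edge $ij$ is wide, by the choice of $g$. So $j$ is thin. Then $|B_t-c|<2\rho$, so $c\in U_j$ and $i$ is obstructed, a contradiction.

Each good block thus contains an end of a chord of length at least $h$, for a set of levels of measure $2h$. Each chord has two ends, so $\Lambda_h(f)\ge hN/3$. Take $Y=\frac{hN}3\mathbf 1_{\mathcal E}$. ∎

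This completes the proof of Theorem 2.

## 4. Proof of Corollary 3

Identify a word with the polygon that it traces, and use the $\ell^1$ norm on $\bigwedge^2\mathbb R^d$. We first show that $\delta(v)=A(v)$ for the standard presentation. Filling each commutator by a unit square gives $A(v)\le\delta(v)$.

Conversely, let $f$ be a filling disc and choose $\theta$ uniformly in $(0,1)^d$. Almost surely, the sets $\{f^i\in\theta_i+\mathbb Z\}$ form a system of co-oriented curves with only transverse double crossings. The expected number of crossings is
$$\sum_{i<j}\operatorname{area}(f^i,f^j)=\operatorname{area}(f).$$
Read the letter $a_i^{\pm1}$ on crossing a curve of the $i$th family. This defines a homomorphism from the fundamental group of the disc minus the crossings to the free group. The boundary maps to $v$, and a small loop around a crossing maps to a conjugate of some $[a_i,a_j]^{\pm1}$. So $\delta(v)$ is at most the number of crossings, and $\delta(v)\le A(v)$.

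Closing the walk by a shortest word instead of a segment changes $A$ by $O(|S_n|^2)$, which has mean $O(n)$. Theorem 2 now gives the stated asymptotics.

For any other finite presentation, filling the relators gives $A(v)\le C\delta(v)$. Rewriting each letter in the standard generators changes $A$ by $O(|v|)$. The usual change-of-presentation estimate [Br] then gives $\delta(v)\le C(A(v)+|v|)$. So the order is again $n\log n$. ∎

## 5. Proof of Theorem 1

A linear map multiplies $W_n$ by the absolute value of its determinant, so assume $\Sigma=I$. Identify $\mathbb R^2$ with $\mathbb C$. A step $X$ then satisfies $\mathbb EX=0$ and $\mathbb EX^2=0$, where the square is complex. Put
$$L=\tfrac12\log n,\qquad\langle u\rangle=\sqrt{1+|u|^2},\qquad u_k=S_k-z,\qquad w_n(z)=i_n(z\sqrt n).$$

### 5.1 A second moment bound, and part (a)

Let $\vartheta(u,x)=\operatorname{Arg}(1+x/u)$ be the signed angle subtended at 0 by the segment from $u$ to $u+x$. Set it to 0 if the segment contains 0. For large $|u|$,
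$$\vartheta(u,X)=\operatorname{Im}\Big(\frac Xu-\frac{X^2}{2u^2}\Big)+O(|u|^{-3}).$$
Hence $|\vartheta(u,X)|\le C\langle u\rangle^{-1}$, and $b(u)=\mathbb E\vartheta(u,X)$ satisfies $|b(u)|\le C\langle u\rangle^{-3}$.

For $z\notin\Gamma_n$,
$$2\pi i_n=\Theta_n+Q_n-\chi,\tag{7}$$
where
$$\Theta_k=\sum_{j<k}\big(\vartheta(u_j,X_{j+1})-b(u_j)\big),\qquad Q_n=\sum_{j<n}b(u_j),\qquad\chi=\vartheta(-z,S_n).$$

The function $i_n$ is supported in a deterministic disc $\Omega_0=\{|z|\le Cn\}$. For each $z$, the process $\Theta_k$ is a martingale. So
$$\mathbb E\int_{\Omega_0}\Theta_k^2\,dz\le Cn\int_{|u|\le C'n}\langle u\rangle^{-2}du\le CnL\qquad(k\le n).\tag{8}$$
The convolution of $\langle\cdot\rangle^{-3}$ with itself is at most $C\langle\cdot\rangle^{-3}$. By (E),
$$\mathbb E\int Q_n^2\,dz\le C\sum_{j,k<n}\mathbb E\langle S_j-S_k\rangle^{-3}\le C\sum_{j,k<n}\frac1{1+|j-k|}\le CnL.$$
Also $\mathbb E\chi(z)^2\le C\min(1,n/|z|^2)$. Integrating the square of (7) over $\Omega_0$ gives
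$$\mathbb E\int w_n^2\,dz\le CL.\tag{9}$$

We now compare with Brownian motion, as in [SY]. Under (Z), let $w$ be the index function of the rescaled Brownian loop. On $\{\Delta_n\le C\log n\}$, the straight-line homotopy shows that $w_n=w$ outside the $Cn^{-1/2}\log n$-neighbourhood of that loop. The complementary event is negligible by Cauchy–Schwarz, because both loops lie in a disc whose area is bounded in $L^2$. By (S),
$$\mathbb E\operatorname{area}\{w_n\ne w\}\le C/L.\tag{10}$$
The same argument shows that, for fixed $R$, the $R$-neighbourhood of $\{S_0,\dots,S_n\}$ has expected area $o(n)$.

Put $K=\lceil L\rceil$. Pointwise,
$$\big||w_n|-\min(|w|,K)\big|\le w_n^2/K+K\mathbf 1_{\{w_n\ne w\}}.$$
By (9) and (10), $W_n/n-\sum_{k\le K}D_k$ is bounded in $L^1$. By (1), so is $\sum_{k\le K}D_k-\frac1\pi\log K$. This proves (a).

### 5.2 The drift is negligible

From now on the steps are symmetric.

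**Lemma 5.** We have $\mathbb E\int|Q_n|\,dz=o(n)$.

*Proof.* Let $\varphi$ be smooth and radial, equal to 1 on $\{|u|\le1\}$ and to 0 on $\{|u|\ge2\}$. For large $R$, put
$$\varphi_R=\varphi(\cdot/R),\qquad\vartheta_R(u,x)=\vartheta(u,x)\varphi_R(u+x/2),\qquad b_R(u)=\mathbb E\vartheta_R(u,X).$$
The function $b_R-\varphi_Rb$ is supported in $\{R/2\le|u|\le3R\}$. There it equals
$$\tfrac12\mathbb E\big[\operatorname{Im}(X/u)\,(X\cdot\nabla\varphi_R(u))\big]+O(R^{-3}).$$
The expectation vanishes, because the tangential and radial components of $X$ are uncorrelated. Thus $\|b_R-b\|_{L^1}\le C/R$. So $Q_n^R=\sum_{k<n}b_R(u_k)$ satisfies $\int|Q_n-Q_n^R|\le Cn/R$.

We use a forward–backward martingale decomposition, in the manner of Lyons and Zheng [LZ]. Since $\vartheta_R(u+x,-x)=-\vartheta_R(u,x)$,
$$\sum_{k<n}\big(b_R(u_k)+b_R(u_{k+1})\big)=\sum_{k<n}\big(b_R(u_k)-\vartheta_R(u_k,X_{k+1})\big)+\sum_{k<n}\big(b_R(u_{k+1})-\vartheta_R(u_{k+1},-X_{k+1})\big).$$
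The first sum on the right is a martingale for each $z$, so its squared $L^2(\mathbb P\otimes dz)$ norm is at most $C_Rn$. After translating $z$ by $S_n$, the second sum becomes the first sum for the reversed walk $(S_{n-j}-S_n)_{j\le n}$. By symmetry, this walk has the law of $S$. Hence $\mathbb E\int(Q_n^R)^2\le C_Rn$.

The support of $Q_n^R$ lies within distance $3R$ of the walk, so it has expected area $o(n)$. Cauchy–Schwarz gives $\mathbb E\int|Q_n^R|=o(n)$. Now let $R\to\infty$. ∎

### 5.3 Indices of order $\log n$

As in the physics literature on winding sectors [CDO], consider the transforms
$$Z_n(\alpha)=\int(1-\cos\alpha w_n)\,dz,\qquad Z(\alpha)=\int(1-\cos\alpha w)\,dz.$$

**Lemma 6.** Fix $\lambda>0$ and put $\nu=\lambda/L$. Then $\nu^{-1}Z_n(2\pi\nu)\to\pi\tanh\lambda$ in $L^1$.

*Proof.* Constants may depend on $\lambda$. Let $\Omega=\{|z|\le L\sqrt n\}$, which lies in $\Omega_0$ for large $n$. Let $\mathcal E$ be the event $\{\max_{k\le n}|S_k|\le L\sqrt n/2\}$. Azuma's inequality gives $\mathbb P(\mathcal E^c)\le Ce^{-cL^2}$. All quantities below are bounded by a power of $n$, so $\mathcal E^c$ is negligible.

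Define
$$\Phi(s,\theta)=(1-\cos\theta)\cosh s,\qquad\zeta_k=(\log\langle u_k\rangle,\Theta_k),\qquad Y_k=\int_\Omega\Phi(\nu\zeta_k)\,dz.$$
Then $Y_0=0$, and the Laplacian of $\Phi$ is $\cosh s$. The argument $s=\nu\log\langle u_k\rangle$ stays in a bounded interval $[0,C]$. For such $s$, the derivatives of $\Phi$ of order at most 3 are bounded, and
$$|\partial_s\Phi|\le Cs,\qquad|\nabla\Phi|\le C\min(1,|\theta|).$$

*The compensator of $Y$.* Write $u=u_k$ and $\xi=\zeta_{k+1}-\zeta_k$. Viewed as a complex number, $\xi$ equals $X_{k+1}/u-X_{k+1}^2/(2u^2)+O(|u|^{-3})$ for large $|u|$. Let $\mathbb E_k$ denote expectation given the first $k$ steps. Then, for all $u$,
$$|\xi|\le C\langle u\rangle^{-1},\qquad\mathbb E_k\xi=\big(O(\langle u\rangle^{-3}),\,0\big),\qquad\mathbb E_k\xi\xi^{T}=\langle u\rangle^{-2}I+O(\langle u\rangle^{-3}).$$
Taylor's formula gives
$$\mathbb E_k\big[\Phi(\nu\zeta_{k+1})-\Phi(\nu\zeta_k)\big]=\frac{\nu^2\cosh(\nu\log\langle u\rangle)}{2\langle u\rangle^2}+O\big(\nu^2\langle u\rangle^{-5/2}\big).$$
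The integral of the main term over $\{|u|\le R\}$ is exactly $\pi\nu\sinh(\nu\log\langle R\rangle)$. On $\mathcal E$, the set $S_k-\Omega$ lies between the centred discs of radii $L\sqrt n/2$ and $2L\sqrt n$. So on $\mathcal E$, uniformly in $k$,
$$\mathbb E_k[Y_{k+1}-Y_k]=\nu\,(\pi\sinh\lambda+o(1)).$$

*The martingale part of $Y$.* We have
$$|Y_{k+1}-Y_k|\le C\nu\int_\Omega\frac{\min(1,\nu|\Theta_k|)}{\langle u_k\rangle}\,dz+C\nu^2L.$$
Split the integral at $|u_k|=\sqrt n/L$, and apply Cauchy–Schwarz to the outer part. The integral is at most
$$C\sqrt n/L+C\nu\sqrt{\log L}\,\|\Theta_k\|_{L^2(\Omega)}.$$
By (8), $\mathbb E|Y_{k+1}-Y_k|^2\le C\nu^2n(\log L)/L$. So the martingale part of $Y_n$ is $o(\nu n)$ in $L^2$. Therefore $Y_n/(\nu n)\to\pi\sinh\lambda$ in $L^1$.

*Conclusion.* On $\mathcal E$, the weight $\cosh(\nu\log\langle u_n\rangle)$ tends to $\cosh\lambda$ uniformly on $\Omega\cap\{|u_n|\ge\sqrt n/L\}$. The omitted disc has area $o(\nu n)$. Hence
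$$\frac1{\nu n}\int_\Omega(1-\cos\nu\Theta_n)\,dz\to\pi\tanh\lambda\quad\text{in }L^1.$$
By (7),
$$|\cos\nu\Theta_n-\cos2\pi\nu i_n|\le\nu|Q_n|+\nu^2|\chi|\,(2\pi|i_n|+|\chi|).$$
We have $\mathbb E\int_\Omega\chi^2\le Cn\log L$. By Lemma 5 and (9), the integral over $\Omega$ of the right side has mean $o(\nu n)$. Finally, on $\mathcal E$ the function $i_n$ is supported in $\Omega$. ∎

### 5.4 The limit law

Fejér's identity $|k|=\frac1\pi\int_0^\pi\frac{1-\cos k\alpha}{1-\cos\alpha}\,d\alpha$, valid for integers $k$, gives
$$\frac{W_n}n=\frac1\pi\int_0^\pi\frac{Z_n(\alpha)}{1-\cos\alpha}\,d\alpha.$$
Fix $K>0$ and split the integral at $a=2\pi K/L$.

On $[0,a]$, substitute $\alpha=2\pi\lambda/L$. By (9), $\mathbb EZ_n(\alpha)\le C\alpha^2L$. Lemma 6 and dominated convergence show that this part converges in $L^1$ to
$$\frac1\pi\int_0^K\frac{\tanh\lambda}\lambda\,d\lambda=\frac1\pi\log\frac{4e^\gamma K}\pi+o_{K\to\infty}(1).\tag{11}$$
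The equality follows by integrating by parts and using $\int_0^\infty\log x\,\operatorname{sech}^2x\,dx=\log(\pi/4)-\gamma$.

On $[a,\pi]$, replacing $Z_n$ by $Z$ costs at most $C/(La)\le C'/K$ in $L^1$, by (10). Summation by parts gives
$$\frac1\pi\int_a^\pi\frac{Z(\alpha)}{1-\cos\alpha}\,d\alpha=\sum_{k\ge1}q_a(k)D_k,\qquad q_a(k)=\frac1\pi\int_a^\pi\frac{\sin((k-\frac12)\alpha)}{\sin(\alpha/2)}\,d\alpha.$$
The Dirichlet integrals $q_a(k)$ are uniformly bounded. They are $O(1/k)$ for fixed $a$, and they tend to 1 as $a\to0$ for fixed $k$.

Also $\sum_{k\geq1}\sin((k-\frac12)\alpha)/(k-\frac12)=\pi/2$ on $(0,\pi]$, with bounded partial sums. Hence
$$\sum_{k\ge1}\frac{q_a(k)}{\pi(k-\frac12)}=\frac1{2\pi}\int_a^\pi\frac{d\alpha}{\sin(\alpha/2)}=\frac1\pi\log\cot\frac a4 .$$
The absolute convergence of (1) now gives, in $L^1$ as $n\to\infty$,
$$\sum_{k\geq1}q_a(k)D_k=\Xi+\frac1\pi\log\frac{\log n}{\pi K}+o(1).\tag{12}$$

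Add (11) and (12). Letting $n\to\infty$ and then $K\to\infty$, we obtain, under the couplings (Z),
$$\mathbb E\Big|\frac{W_n}n-\frac1\pi\Big(\log\log n+\gamma+\log\frac4{\pi^2}\Big)-\Xi\Big|\longrightarrow0.\tag{13}$$
This proves the convergence in distribution.

To see that $\Xi$ is not constant, write $w=w'+w''+\tau$. Here $w'$ and $w''$ are the index functions of the two halves of the path, each closed by its chord, and $\tau$ is that of the triangle $[B_0,B_{1/2},B_1]$. Integrate $\min(|w|,K)$, use subadditivity, subtract the centring in (1), and let $K\to\infty$. This gives
$$\Xi\le\tfrac12(\Xi'+\Xi'')+\int|\tau|-2\operatorname{area}\{w'=1,\ w''=-1\},$$
where $\Xi'$ and $\Xi''$ are copies of $\Xi$. With positive probability, $B$ closely follows a circle anticlockwise during $[0,\frac12]$ and clockwise during $[\frac12,1]$. The last two terms then have a negative sum, which is impossible if $\Xi$ is constant.

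### 5.5 The mean of $\Xi$

By (13), it remains to show that $\mathbb E\Xi=(1-\log2)/\pi$.

Let $\theta_t(z)$ be the angle swept by $B$ about $z$ up to time $t$. Let $T$ be an independent exponential time of mean 2, and put $x=2k-1$. By reflection symmetry and scaling,
$$\mathbb ED_k=2\int\mathbb P(\theta_1(z)>\pi x)\,dz=\int\mathbb P(\theta_T(z)>\pi x)\,dz.$$

For $|z|=r$, the density of $(|B_T-z|,\theta_T(z))$ with respect to $r'\,dr'\,d\theta$ is the Green function of $1-\Delta$ on the universal cover of the punctured plane. Its classical Kontorovich–Lebedev representation is
$$\frac1{\pi^2}\int_0^\infty K_{is}(r)K_{is}(r')\sinh(\pi s)\,e^{-s|\theta|}\,ds,$$
where $K_{is}$ is the modified Bessel function. We also have
$$\int_0^\infty rK_{is}(r)\,dr=\frac{\pi s/2}{\sinh(\pi s/2)}.$$

For $\theta>\pi$, the bound $|K_{is}|\le K_0$ allows us to integrate the density against $2\pi r\,dr\,r'dr'$ under the integral sign. Integrating next over $\theta>\pi x$ gives
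$$\mathbb ED_k=\pi\int_0^\infty s\coth(\pi s/2)\,e^{-\pi xs}\,ds=\frac2\pi\Big(\sum_{j\ge x}\frac1{j^2}-\frac1{2x^2}\Big).$$

Let $\mathsf H_m$ be the $m$th harmonic number. Exchanging the order of summation,
$$\sum_{k\le m}\mathbb ED_k=\frac2\pi\Big(\frac12\mathsf H_{2m}+m\sum_{j>2m}j^{-2}\Big)=\frac{\mathsf H_{2m}+1}\pi+o(1).$$
On the other hand,
$$\sum_{k\le m}\frac1{\pi(k-\frac12)}=\frac{2\mathsf H_{2m}-\mathsf H_m}\pi.$$
The difference tends to $(1-\log2)/\pi$. This completes the proof of Theorem 1. ∎

## References

[B] T. Budd, *Winding of simple walks on the square lattice*, J. Combin. Theory Ser. A 172 (2020); arXiv:1709.04042.

[Br] M. Bridson, *The geometry of the word problem*, in Invitations to Geometry and Topology, Oxford Univ. Press, 2002.

[CDO] A. Comtet, J. Desbois and S. Ouvry, *Winding of planar Brownian curves*, J. Phys. A 23 (1990), 3563.

[E] C.-G. Esseen, *On the concentration function of a sum of independent random variables*, Z. Wahrsch. Verw. Gebiete 9 (1968), 290–308.

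[LZ] T. Lyons and W. Zheng, *A crossing estimate for the canonical process on a Dirichlet space and a tightness result*, Astérisque 157–158 (1988), 249–271.

[Sa] I. Sauzedde, *Lévy area without approximation*, arXiv:2101.03992.

[SY] B. Schapira and R. Young, *Windings of planar random walks and averaged Dehn function*, Ann. Inst. H. Poincaré Probab. Statist. 47 (2011), 130–147; arXiv:0807.2192.

[Sp] F. Spitzer, *Electrostatic capacity, heat flow, and Brownian motion*, Z. Wahrsch. Verw. Gebiete 3 (1964), 110–121.

[W] W. Werner, *Sur les points autour desquels le mouvement brownien plan tourne beaucoup*, Probab. Theory Related Fields 99 (1994).

[Y] R. Young, *Averaged Dehn functions for nilpotent groups*, Topology 47 (2008); arXiv:math/0510665.

[Z] A. Yu. Zaitsev, *Multidimensional version of the results of Komlós, Major and Tusnády for vectors with finite exponential moments*, ESAIM Probab. Statist. 2 (1998), 41–108.
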